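\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\let\al=\alpha \let\om=\omega \let\pa=\partial \let\na=\nabla
\let\ep=\epsilon \let\vp=\varphi \let\ls=\lesssim \let\gs=\gtrsim
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Pn}{P_{\neq0}}
\newcommand{\sH}{\mathsf H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Enhanced dissipation for data independent of the viscosity]{Nonlinear enhanced dissipation for the Kolmogorov and Poiseuille flows with data independent of the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
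We prove that, among even vorticities, the Kolmogorov flow on a non-square torus has a basin of enhanced dissipation which does not shrink with the viscosity $\nu$. A perturbation of small size $\ep$ in $L^2$, with no relation between $\ep$ and $\nu$, loses its non-shear part at the rate $e^{-c\sqrt\nu t}$ after a waiting time $O(\ep^{2/5}/\nu)$. A waiting time $c\ep^{4/3}/\nu$ does occur. Every even solution whose ratio of enstrophy to energy is below the second eigenvalue of the Laplacian becomes a shear flow in time $O(1/\nu)$, up to an error $e^{-c/\sqrt\nu}$. The proof covers a class of linearly stable shear flows, including some on the square torus. For the Poiseuille flow with Navier-slip walls, it needs neither symmetry nor smallness.
\end{abstract}
\maketitle

\section{Introduction}

We consider the Navier-Stokes equations in vorticity form,
\begin{equation}\label{NS}
\left\{\begin{array}{l}
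\pa_t\om-\nu\Delta\om+V\cdot\na\om=0,\\
V=(\pa_y\psi,-\pa_x\psi),\quad -\Delta\psi=\om,\\
\om|_{t=0}=\om_0,
\end{array}\right.
\end{equation}
on $\T^2_\delta=\T_{2\pi\delta}\times\T_{2\pi}$. Here $\nu>0$, and $\om_0\in L^2$ has zero mean. We write $P_0$ for the average in $x$, $\Pn=I-P_0$, and $\|\cdot\|$ for the $L^2$ norm.

The solution $e^{-\nu t}\cos y$ is known as the Kolmogorov flow, or bar state. When $\delta<1$ and $\nu$ is small, computed solutions settle near a bar state long before viscosity removes their energy. Beck and Wayne \cite{BW} proposed to explain this metastability by enhanced dissipation: the non-shear part of a perturbation should decay like $e^{-c\sqrt\nu t}$. Wei, Zhang and Zhao \cite{WZZ} proved this for the linearized equation; see also \cite{IMM,LWZ,WZ}.

The known results for \eqref{NS} itself require the perturbation to vanish with $\nu$. Lin and Xu \cite{LX} obtained a qualitative enhanced decay for perturbations of size $\nu$ in $L^2$. The rate $\sqrt\nu$ was reached in \cite{WZZ} for size $\nu^{\frac23+}$ in $L^2$, and by Chen, Jia, Wei and Zhang \cite{CJWZ} for size $\nu^{\frac13}$ in $H^3$. The last authors expect their exponent to be sharp in Sobolev spaces, for a decay that starts at once. They ask whether a size independent of $\nu$ is possible in Gevrey spaces, as it is near the Couette flow \cite{BMV}.

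These results do not explain the metastability of a fixed initial datum as $\nu\to0$. Ordinary viscous decay brings such a datum below the thresholds only after a time of order $\nu^{-1}\log\nu^{-1}$. By then the bar state has itself decayed by a power of $\nu$.

The first part of this paper treats fixed data. We call $\om$ \emph{even} if $\om(-x,-y)=\om(x,y)$. This property is preserved by \eqref{NS}. For even data, the smallness in terms of $\nu$ can be removed completely if the decay is allowed to start after a waiting time.

\begin{theorem}\label{T:small}
Given $\delta\in(0,1)$, there are $\ep_0,c_1,C>0$, with $C\ep_0^{2/5}\le\frac12$, such that the following holds for every $\nu>0$. If $\om_0$ is even and $\|\om_0-\cos y\|\le\ep\le\ep_0$, then for all $t\ge0$,
\[
\|\Pn\om(t)\|\le C\ep\exp\Big(-c_1\sqrt\nu\,\big(\min\{t,\nu^{-1}\}-C\ep^{\frac25}\nu^{-1}\big)_+\Big).
\]
\end{theorem}

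The second result concerns data which need not be close to any shear flow. Let $\Lambda=\min\{4,\delta^{-2}\}$ be the second positive eigenvalue of $-\Delta$, counted without multiplicity.

\begin{theorem}\label{T:large}
Let $\delta\in(0,1)$, and let $\om_0$ be even with $\|\om_0\|^2<\Lambda\|V(0)\|^2$. There are $\tau_*,c_1,C>0$, depending only on $\delta,\|\om_0\|,\|V(0)\|$, such that for every $\nu>0$,
\[
\|\Pn\om(t)\|\le Ce^{-c_1/\sqrt\nu}\qquad\text{for all }t\ge\tau_*/\nu.
\]
\end{theorem}

For $\delta\ge\frac12$, the datum $\cos(x/\delta)$ shows that the constant $\Lambda$ is optimal. The third result shows that a waiting time is unavoidable.

\begin{theorem}\label{T:lower}
Given $\delta\in(0,1)$, there is $c_2>0$ such that for every small $\ep>0$ there is a smooth even $\om_0$ with $\|\om_0-\cos y\|\le\ep$ for which, for every $\nu>0$,
\[
\|\Pn V(t)\|\ge c_2\ep^{\frac43}\qquad\text{for }0\le t\le c_2\ep^{\frac43}/\nu.
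\]
\end{theorem}

Thus, in the variable $\nu t$ and in the limit $\nu\to0$, the non-shear part can survive for a positive time, but it becomes extinct in finite time. We do not know the optimal exponent between $\frac25$ and $\frac43$.

\begin{remark}\label{R:sym}
We have not been able to remove the symmetry from Theorems \ref{T:small} and \ref{T:large}. Without it, we obtain only the averaged bound
\begin{equation}\label{avg}
\nu\int_0^{1/\nu}\|\Pn\om\|^2dt\le C(\nu+\ep)^{\frac12}\ep^2\qquad\text{if }\ \|\om_0-\cos y\|\le\ep\le\ep_0 .
\end{equation}
\end{remark}

The second part of this paper concerns other shear flows. On the torus we prove the following criterion, for any aspect ratio.

\begin{theorem}\label{T:general}
Let $\delta,\tau>0$. Let $b_0(y)$ be smooth and even with zero mean, and suppose that the smooth function $b_0'(y)/\sin y$ is negative everywhere. Let $(U_s,0)$ be the velocity of $e^{s\pa_y^2}b_0$, and assume that
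\begin{equation}\label{spec}
-\pa_y^2+\delta^{-2}+U_s''/U_s>0\quad\text{on }L^2(\T_{2\pi})\qquad\text{for }0\le s\le\tau.
\end{equation}
There are $\ep_0,\nu_0,c_1,C>0$ such that if $\nu\le\nu_0$, $\om_0$ is even and $\|\om_0-b_0\|\le\ep\le\ep_0$, then
\[
\|\Pn\om(t)\|\le C\ep\exp\Big(-c_1\sqrt\nu\,\big(t-C\ep^{\frac25}\nu^{-1}\big)_+\Big)\qquad\text{for }0\le t\le\tau/\nu .
\]
\end{theorem}

Apart from the borderline case, \eqref{spec} is exactly linear stability: if the operator has a negative eigenvalue, then $U_s$ is linearly unstable for the Euler equations \cite{Lin,LX}.

The square torus was singled out as a problem in \cite{WZZ}. Theorem \ref{T:small} is false there, because of the solutions $e^{-\nu t}(\cos y+\ep\cos x)$; see \cite{CEW2} for further obstructions. Nevertheless, the bar state lies on the boundary of an open set of even data for which all non-shear modes, including $\cos x$, undergo enhanced dissipation.

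\begin{corollary}\label{C:square}
There is $\beta_0>0$ such that the conclusion of Theorem \ref{T:general} holds for $\delta=1$, any $\tau>0$, and $b_0=\cos y-\beta\cos3y$ with $0<\beta\le\beta_0$.
\end{corollary}

No symmetry is needed when the background vorticity is monotone. We show this for the Poiseuille flow in the channel $\T_{2\pi\delta}\times(-1,1)$, with the Navier-slip condition on the perturbation:
\begin{equation}\label{NSP}
\left\{\begin{array}{l}
\pa_t\om-\nu\Delta\om+V\cdot\na\om=0,\qquad \om|_{t=0}=\om_0,\\
V=(1-y^2+\pa_y\psi,-\pa_x\psi),\quad-\Delta\psi=\om-2y,\\
\psi=\om-2y=0\quad\text{at }y=\pm1 .
\end{array}\right.
\end{equation}
Ding and Lin \cite{DL} proved enhanced dissipation for perturbations of size $\nu^{\frac23}$. See \cite{CEW1,Zh} for the domain $\T\times\R$, and \cite{Ch} for further thresholds. Our result holds for all data.

\begin{theorem}\label{T:P}
Given $\delta>0$, there are $c_1,C>0$ such that for every $\nu\in(0,1]$ and every $\om_0\in L^2$, the solution of \eqref{NSP} satisfies, with $\ep=\|\om_0-2y\|$,
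\[
\|\Pn\om(t)\|\le C\ep\exp\Big(-c_1\sqrt\nu\,\big(t-C\nu^{-1}\log(1+\ep^{\frac25})\big)_+\Big)\qquad\text{for all }t\ge0.
\]
\end{theorem}

\section{Sketch of the proof}

Let $b(t,y)$ be a stable shear solution, and suppose that $f=\om-b$ has size $\eta$ in $L^2$ at some time. Here $\eta$ is small but unrelated to $\nu$. We do not try to follow $f$ by the linearized equation. We use only two integral estimates.

\subsection{Two estimates}
The first, proved in section 5, is
\begin{equation}\label{s1}
\sup\|f\|^2+\nu\int\|\na f\|^2dt\le C\eta^2
\end{equation}
on an interval of length at most $1/\nu$. It comes from Arnold's energy-Casimir functional \cite{Ar}, adapted to $b(t)$. Gallay and \v Sver\'ak \cite{GS} used Arnold's quadratic forms to control viscous vortices uniformly in the Reynolds number. We use the full nonlinear functional, so that the transport term cancels exactly and every error carries a factor $\nu$.

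This is where the symmetry enters. On the torus, the stream function $\phi$ of $b$ has to be a bi-Lipschitz function $g(b)$. Then $-\phi''=g^{-1}(\phi)$, which forces $\phi$ to be even about its critical points.

The second estimate, proved in section 4, is
\begin{equation}\label{s2}
\int\|\Pn f\|^2dt\le C\lambda\int\|\na f\|^2dt+C\lambda^{-1}\eta^2\qquad\text{if }\lambda^2\ge\nu+\eta .
\end{equation}
It says that, on average in time, the non-shear part lives at frequencies above $\lambda^{-1/2}$. This quantifies the mechanism of \cite{CKRZ,LX}. We derive it from an estimate for the Rayleigh equation by a Fourier transform in time, as in \cite{BZ}. The viscous and nonlinear terms are both treated as forces.

\subsection{Changing the background flow}
By \eqref{s1} and \eqref{s2}, within a time $C\lambda/\nu$ there is a moment at which $f$ lies within $\eta/2$ of a shear flow with frequencies below $\lambda^{-1/2}$. We add this shear flow to $b$ and start again, as in the excess-decay iterations of De Giorgi and Campanato. With $\lambda=\nu^{1/2}+\eta^{2/5}$, the changes of $b$ are summable in $C^4$, so the background remains stable. Starting from $\eta=\ep$, the first $n$ halvings take a time at most
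\[
C\ep^{2/5}\nu^{-1}+Cn\nu^{-1/2}.
\]
This gives both the waiting time and the rate. The details are in section 6, and Theorem \ref{T:lower} is proved in section 7.

\section{Admissible shear flows}

We treat the torus and the channel together. In both cases, solutions with $L^2$ data are global and unique, belong to $C_tL^2\cap L^2_{t,\rm loc}H^1$, and are smooth for $t>0$. Set
\begin{align*}
&\text{torus:}&&b_*=0,&&e_n=\cos ny,&&\sH=H^1(\T_{2\pi}),&&\theta=\sin y,\\
&\text{channel:}&&b_*=2y,&&e_n=\sin\tfrac{n\pi(y+1)}2,&&\sH=H^1_0(-1,1),&&\theta=y^2-1.
\end{align*}
For $h=\sum_{n\ge1}h_ne_n$, let $|h|_X=\sum n^4|h_n|$. The heat flow does not increase this norm. A profile $b=b_*+\sum_{n\ge1} b_ne_n$ has a velocity $(U(y),0)$, given by \eqref{NS} or \eqref{NSP}, and $U'=-b$. On the torus we put $\phi=\sum n^{-2}b_ne_n$, so that $U=\phi'$, and $K=-U''/U$. There $|y-z|$ denotes the distance in $\T_{2\pi}$.

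\begin{definition}
Let $\sigma\in(0,1)$. The profile $b$ is admissible if $|b-b_*|_X\le\sigma^{-1}$ and
\begin{itemize}
\item in the channel, $b'\ge\sigma$;
\item on the torus, $-b'\ge\sigma\sin y$ on $[0,\pi]$, and $-\pa_y^2+\delta^{-2}-K\ge\sigma$ on $L^2(\T_{2\pi})$.
\end{itemize}
\end{definition}

Unless stated otherwise, the constants in $\ls$, $\sim$ and $O(\cdot)$ depend only on $\delta$ and $\sigma$. The next lemma does not use the condition on $K$, and shows that $K$ is well defined.

\begin{lemma}\label{L:profile}
Let $b$ be admissible. Then $\|U\|_{C^4}\ls1$, and the following hold.
\begin{itemize}
\item[1.] On the torus, $b=B(\cos y)$ and $\phi=\Phi(\cos y)$, where $B,\Phi$ are bounded in $C^2[-1,1]$ and $B',\Phi'\ge\sigma$. Thus $K=(B'/\Phi')(\cos y)\sim1$ and $|K'|\ls1$.
\item[2.] $U$ attains its maximum $a$ at one point $y_0$, and $a-U\sim|y-y_0|^2$. We have $|U'|\sim|y-y_0|$ in the whole channel. On the torus this holds on the arc $\{U\ge-a/2\}$, and $a\sim1$.
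\item[3.] $U''\theta\ge0$ and $U''\theta+(U')^2\gs1$.
\end{itemize}
\end{lemma}

\begin{proof}
On the torus, take $B=\sum b_nT_n$ and $\Phi=\sum n^{-2}b_nT_n$. The Chebyshev polynomials $T_n$ satisfy $|T_n'|\le n^2$ and $|T_n''|\le n^4$ on $[-1,1]$, which gives the $C^2$ bounds. Since $b'=-B'(\cos y)\sin y$, we have $B'\ge\sigma$. The function $U+\sigma\sin y$ is convex on $[0,\pi]$ and vanishes at the endpoints, so it is nonpositive there. As $U=-\Phi'(\cos y)\sin y$, this gives $\Phi'\ge\sigma$.

It follows that $a\sim1$ and $|\sin y_0|\gs1$. Moreover,
\[
|U'|=|B(\cos y)|\sim|\cos y-\cos y_0|\sim|y-y_0||y+y_0|.
\]
Since $U(-y_0)=-a$, we get 2. In the channel, $b$ increases from $-2$ to $2$ with $b'\sim1$, which gives 2 and $1-|y_0|\gs1$. In both cases $U''\theta\gs\theta^2$, and $|\theta|\gs1$ near the zeros of $U'$. This proves 3.
\end{proof}

\begin{lemma}\label{L:g}
Let $b(t)$ be admissible and solve $\pa_tb=\nu\pa_y^2b$ on an interval $J$. Let $p=y$ in the channel, and $p=\phi$ or $p=\cos jy$ on the torus. There is $g\in C^1(J\times\R)$ with $g(t,b)=p$ and
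\[
|g_s|\ls1,\qquad |g_s(t,s)-g_s(t,s')|+\nu^{-1}|g_t(t,s)-g_t(t,s')|\ls|s-s'|,
\]
where the constants may depend on $j$. If $p=y$ or $p=\phi$, then $g_s\sim1$. If $p=\phi$, then $g_s(t,b)=1/K$.
\end{lemma}

\begin{proof}
Write $b=B(t,\zeta)$ and $p=\Psi(t,\zeta)$, where $\zeta=\cos y$ on the torus and $\zeta=y$ in the channel. For $|\zeta|\le1$, the bound in $X$ and the heat equation give
\[
|B_\zeta|+|B_{\zeta\zeta}|+\nu^{-1}(|B_t|+|B_{t\zeta}|)\ls1,
\]
and the same holds for $\Psi$. Also $B_\zeta\ge\sigma$. Extend $B$ and $\Psi$ to $C^1$ functions which are affine in $\zeta$ for $\pm\zeta\ge1$, and define $g$ by $g(t,B)=\Psi$. Then
\[
g_s(t,B)=\Psi_\zeta/B_\zeta,\qquad g_t(t,B)=\Psi_t-(\Psi_\zeta/B_\zeta)B_t .
\]
The quotient $\Psi_\zeta/B_\zeta$ is Lipschitz in $\zeta$ and constant for $\pm\zeta\ge1$. All the claims follow.
\end{proof}

\section{The inhomogeneous Rayleigh equation}

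\subsection{A uniform estimate}
Let $b$ be admissible, $|\al|\ge1/\delta$, $c\in\R$ and $W=U-c$. We study
\begin{equation}\label{Ray}
Wf+U''\vp=F,\qquad -\vp''+\al^2\vp=f,\qquad f,\vp\in\sH .
\end{equation}
Note that $\|\vp\|_{H^1}\ls\|f\|$. For $0<\ell\le1$, put
\[
\|h\|_\ell=\|h\|+\ell\|h'\|,\qquad\|F\|_{-\ell}=\sup\big\{|\ip Fh|:\ h\in\sH,\ \|h\|_\ell\le1\big\},
\]
and let $\|\na_\al\vp\|^2=\|\vp'\|^2+\al^2\|\vp\|^2$.

\begin{proposition}\label{P:Ray}
Uniformly in $b,\al,c$ and $\ell$, every solution of \eqref{Ray} satisfies
\[
\|f\|\ls\mathcal E:=\ell\|f\|_{H^1}+\ell^{-2}\|F\|_{-\ell}.
\]
\end{proposition}

For the Kolmogorov profile and $\ell=\nu^{1/4}$, this is closely related to the resolvent estimates of \cite{IMM,LWZ}. Like those works, we argue by contradiction and use multipliers adapted to the critical layers.

Fix $L\sim1$ so large that $\operatorname{Re}\ip Ff\ge\|f\|^2$ whenever $c\le-L$. The main case is
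\begin{equation}\label{range}
0\le c<a\quad\text{on the torus},\qquad -L\le c<a\quad\text{in the channel}.
\end{equation}
In this case we set
\[
d_0=(a-c)^{\frac12},\qquad d=d_0+\ell,\qquad\mu=\ell d,\qquad\rho=(W^2+\mu^2)^{\frac12}.
\]
Thus $\ell^2\le\mu\le d^2\ls1$. Let $Z$ consist of the zeros of $W$ and, in the channel, the points $\pm1$. Let $r(y)=\operatorname{dist}(y,Z)$.

\begin{lemma}\label{L:weight}
Assume \eqref{range}. Then
\begin{equation}\label{w1}
|\rho'|\le|U'|\ls d+\rho^{\frac12}\ls\rho/\ell,\qquad\rho\gs d(r+\ell),
\end{equation}
and for $h\in\sH$,
\begin{align}
\|\mu h/\rho\|^2&\ls\ell\|h\|\|h\|_{H^1},\label{w2}\\
\|h/\rho\|&\ls d^{-1}\|h'\|+\|\mu h/\rho^2\|.\label{w3}
\end{align}
\end{lemma}

\begin{proof}
We have $(U')^2\ls a-U\le d^2+\rho$ and $\rho\ge\ell d\ge\ell^2$. This gives the first part of \eqref{w1}.

Let $\xi=(a-U)^{1/2}$, so that $W=(d_0-\xi)(d_0+\xi)$. By Lemma \ref{L:profile}, $\xi$ is monotone with $|\xi'|\gs1$ on each side of $y_0$, in the channel or on the arc $\{U\ge-a/2\}$. Hence $|d_0-\xi|\gs r$ there. (If $\xi$ does not reach $d_0$ on one side of the channel, compare with its value at the wall.) Therefore $|W|\gs r(d_0+r)$. This also holds on the rest of the torus, where $|W|\ge a/2$. So
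\[
\rho\gs r(d_0+r)+\ell(d_0+\ell)\gs d(r+\ell).
\]
In particular $\|\mu/\rho\|^2\ls\ell$, and \eqref{w2} follows from $\|h\|_{L^\infty}^2\ls\|h\|\|h\|_{H^1}$.

Hardy's inequality, applied to $h-h(z)$ for each $z\in Z$, gives
\[
d^2\|h/\rho\|^2\ls\|h'\|^2+\ell^{-1}\sum_{z\in Z}|h(z)|^2 .
\]
The walls contribute nothing. If $W(z)=0$, then $|U'(z)|\ls d_0$, so $\rho\sim\mu$ for $|y-z|\le\ell$. Consequently
\[
\ell^{-1}|h(z)|^2\ls\|h'\|^2+\ell^{-2}\int_{|y-z|\le\ell}|h|^2dy\ls\|h'\|^2+d^2\|\mu h/\rho^2\|^2,
\]
which proves \eqref{w3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Ray}]
On the torus $U$ is odd, so after reflecting $y$ we may assume $c\ge0$. There we set $w=f-K\vp$. Then
\begin{equation}\label{weq}
Ww=cK\vp+F,\qquad \ip w\vp=\|\na_\al\vp\|^2-\int K|\vp|^2dy\gs\|\na_\al\vp\|^2 .
\end{equation}
The inequality holds because the form is at least $\sigma\|\vp\|^2$ and $K$ is bounded. It follows that $\|w\|\sim\|f\|$ and $\|w\|_{H^1}\ls\|f\|_{H^1}$. In the channel we set $w=f$.

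If $c\le-L$, then $\|f\|^2\le\|F\|_{-\ell}\|f\|_\ell\le\mathcal E(\|f\|+\mathcal E)$, which suffices. If $c\ge a$, we use the identities
\begin{align*}
\int\frac{c-U}K|w|^2dy+c\ip\vp w&=-\ip F{w/K}&&\text{on the torus},\\
\int\frac{c-U}{|U''|}|w|^2dy+\|\na_\al\vp\|^2&=\ip F{w/U''}&&\text{in the channel}.
\end{align*}
They give $\||y-y_0|w\|^2\ls\|F\|_{-\ell}\|w\|_\ell$. Thus
\[
\|w\|^2\le2\ell\|w\|_{L^\infty}^2+\ell^{-2}\||y-y_0|w\|^2\ls\mathcal E(\|f\|+\mathcal E),
\]
which again suffices.

Suppose now that the estimate fails in the range \eqref{range}. Then there is a sequence of $(b,\al,c,\ell,f)$, whose index we omit, such that
\begin{equation}\label{norm}
\|f\|+d^{-1}\|\na_\al\vp\|=1,\qquad\mathcal E=o(1).
\end{equation}

{\bf Step 1.} Regularization of the equation.

By \eqref{w2},
\begin{equation}\label{layer}
\|\mu f/\rho\|+\|\mu w/\rho\|+\|\mu\vp/\rho\|=o(1).
\end{equation}
We have $F\in\sH$ and $F'=U'f+Wf'+(U''\vp)'$. So \eqref{w1} and \eqref{norm} give $\ell\|F'/\rho\|\ls1$, and then
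\[
\|F/\rho\|_\ell+\ell^2\|F/\rho^2\|_\ell\ls1+\|F/\rho\|.
\]
Recall that $\|F\|_{-\ell}=o(\ell^2)$. Pairing $F$ first with $F/\rho^2$ and then with $F/\rho$, we obtain
\begin{equation}\label{Fsmall}
\|F/\rho\|=o(1),\qquad\|F/\rho^{\frac12}\|=o(\ell).
\end{equation}
Multiplying \eqref{Ray} by $W/\rho^2$ gives
\begin{equation}\label{reg}
f+\frac{U''W}{\rho^2}\vp=q:=\frac{WF+\mu^2f}{\rho^2}.
\end{equation}
By \eqref{w1}, $|U'q|\ls(d+\rho^{1/2})|F|/\rho+d\mu|f|/\rho$. Using also $U''\vp=F-Wf$, we deduce from \eqref{layer} and \eqref{Fsmall} that
\begin{equation}\label{q}
\|q\|=o(1),\quad\|U'q\|=o(d),\quad\|U''\vp/\rho\|\ls1,\quad\|\mu U''\vp/\rho^2\|=o(1).
\end{equation}
It now suffices to prove, along a subsequence, that
\begin{equation}\label{goal}
\|\na_\al\vp\|=o(d).
\end{equation}
Indeed, \eqref{w3} with $h=U''\vp$ then gives $\|U''\vp/\rho\|=o(1)$. By \eqref{reg}, $\|f\|=o(1)$, and this contradicts \eqref{norm}.

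{\bf Step 2.} The case of the torus with $c\to0$.

Here $d\sim1$. Since $c=-U''/K-W$, \eqref{q} gives $\|c\vp/\rho\|\ls1$. By \eqref{weq}, $\rho^2w=W(cK\vp+F)+\mu^2w$. Hence, by \eqref{layer} and \eqref{Fsmall},
\[
\|\na_\al\vp\|^2\ls\ip w\vp\ls\int\frac{c|\vp|^2}\rho dy+o(1).
\]
The set $\{r\le\sqrt c\}$ contributes $O(c^{1/4}\|c\vp/\rho\|\|\vp\|_{L^\infty})$ to the integral. Its complement contributes $O(\sqrt c)$, by \eqref{w1}. This proves \eqref{goal}.

{\bf Step 3.} The remaining cases: estimate of $\al\vp$.

Along a subsequence, $|U''|+\rho$ is now bounded below by a positive number. In the channel this is clear, and on the torus $|U''|+|W|\gs c$. We allow constants to depend on this number. Then \eqref{layer} and \eqref{q} yield
\begin{equation}\label{phi}
\|\vp/\rho\|\ls1,\qquad\|\mu\vp/\rho^2\|=o(1).
\end{equation}
Put $\Theta=\vp'-(\rho'/\rho)\vp$. We have
\[
\frac{\rho'}\rho=\frac{WU'}{\rho^2},\qquad\frac{\rho''}\rho=\frac{WU''}{\rho^2}+\frac{\mu^2(U')^2}{\rho^4},\qquad
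\|\Theta\|^2=\|\vp'\|^2+\int\frac{\rho''}\rho|\vp|^2dy .
\]
So pairing \eqref{reg} with $\vp$ gives
\[
\|\Theta\|^2+\al^2\|\vp\|^2=\ip q\vp+\|\mu U'\vp/\rho^2\|^2 .
\]
By \eqref{w1} and \eqref{phi}, $\|W\vp/\rho^2\|_\ell\ls\|\vp/\rho\|+d^{-1}\|\vp'\|\ls1$, and
\begin{align*}
|\ip q\vp|&\le\|F\|_{-\ell}\|W\vp/\rho^2\|_\ell+\mu\|\mu f/\rho\|\|\vp/\rho\|=o(d^2),\\
\|\mu U'\vp/\rho^2\|^2&\ls d^2\|\mu\vp/\rho^2\|^2+\mu\|\mu\vp/\rho^2\|\|\vp/\rho\|=o(d^2).
\end{align*}
Therefore $\|\Theta\|+|\al|\|\vp\|=o(d)$.

{\bf Step 4.} The remaining cases: estimate of $\vp'$.

Multiplying \eqref{reg} by $U'$, we find
\[
R:=U'f+U''\vp'=U'q+U''\Theta,\qquad\|R\|=o(d).
\]
Insert $f=-\vp''+\al^2\vp$ and integrate by parts. There are no boundary terms, as $\theta$ and $\vp$ vanish at the walls. For a fixed $M$ we get
\[
\operatorname{Re}\ip R{\theta\vp'+MU'\vp}=\int\Big(\frac32U''\theta+\frac12U'\theta'+M(U')^2\Big)|\vp'|^2dy+O\big(\al^2\|\vp\|^2+\|\vp\|\|\vp'\|\big).
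\]
By Lemma \ref{L:profile}, the coefficient of $|\vp'|^2$ is bounded below by a positive constant if $M$ is large. The left side and the error are $o(d^2)$. Thus $\|\vp'\|=o(d)$, and \eqref{goal} follows.
\end{proof}

\subsection{A space-time estimate for the nonlinear equation}
From now on, $\om$ solves \eqref{NS} or \eqref{NSP}. Given $b(t,y)$, we write
\[
f=\om-b,\qquad\vp=(-\Delta)^{-1}f,\qquad v=(\pa_y\vp,-\pa_x\vp),
\]
with Dirichlet conditions in the channel. Thus $V=(U,0)+v$. The function $f$ has zero mean or zero boundary values, so $\|f\|\ls\|\na f\|$. The next proposition does not require $\om$ to be even.

\begin{proposition}\label{P:mix}
For $t$ in a compact interval $J$, let $b(t)$ be admissible, up to a translation in $y$ in the case of the torus. Assume that for $t,s\in J$,
\[
\nu\le\kappa,\qquad\|f(t)\|\le\eta\le\kappa,\qquad\|U(t)-U(s)\|_{C^2}\le\kappa|t-s|.
\]
Then
\[
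\int_J\|\Pn\om\|^2dt\ls\kappa^{\frac12}\int_J\|\na f\|^2dt+\kappa^{-\frac12}\eta^2 .
\]
\end{proposition}

\begin{proof}
Let $f_{\neq}=\Pn\om$, $\mathcal L(t)=U(t)+U''(t)(-\Delta)^{-1}$ and $G=\nu\na f-vf$. Then
\[
\pa_tf_{\neq}+\pa_x\mathcal L(t)f_{\neq}=\Pn\na\cdot G,\qquad\|G\|\le\nu\|\na f\|+\|v\|_{L^4}\|f\|_{L^4}\ls\kappa\|\na f\|.
\]
Let $T_0=\kappa^{-1/2}$, and suppose that $J_s=[s-T_0,s+T_0]\subset J$. Let $\chi_s(t)=\cos\frac{\pi(t-s)}{2T_0}$ on $J_s$, and $\chi_s=0$ elsewhere. Then
\[
\big(\pa_t+\pa_x\mathcal L(s)\big)(\chi_sf_{\neq})=\chi_s'f_{\neq}+\chi_s\pa_x\big(\mathcal L(s)-\mathcal L(t)\big)f_{\neq}+\chi_s\Pn\na\cdot G,
\]
and $|\chi_s'|+\|\mathcal L(s)-\mathcal L(t)\|_{L^2\to L^2}\ls\kappa^{1/2}$ on $J_s$.

Take the Fourier transform in $(t,x)$ and divide by $i\al$, where $\al$ is the wave number in $x$. The result has the form \eqref{Ray} with $c$ real. Since $\|h\|_{-\ell}\le\|h\|$ and $\|h'\|_{-\ell}\le\ell^{-1}\|h\|$, Proposition \ref{P:Ray} and Plancherel's formula give
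\[
\int\chi_s^2\|f_{\neq}\|^2dt\le C_0(\ell^2+\ell^{-6}\kappa^2)\int_{J_s}\|\na f\|^2dt+C_0\ell^{-4}\kappa\int_{J_s}\|f_{\neq}\|^2dt .
\]
If $4C_0\kappa>1$, the proposition follows from Poincar\'e's inequality. Otherwise choose $\ell^4=4C_0\kappa$, and sum over all $s\in\min J+T_0\mathbb N$ with $J_s\subset J$. Almost every time lies in at most two of the $J_s$, so the last terms add up to at most $\frac12\int_J\|f_{\neq}\|^2dt$. Moreover, $\sum\chi_s^2=1$ on $J$ outside a set of length at most $3T_0$, and on that set we use $\|f_{\neq}\|\le\eta$.
\end{proof}

\section{The energy-Casimir estimate}

\begin{proposition}\label{P:energy}
There is $\eta_0=\eta_0(\delta,\sigma)>0$ such that the following holds for every $\nu>0$. Let $b(t)$ be admissible and solve $\pa_tb=\nu\pa_y^2b$ on $J=[t_0,t_1]$, where $t_1-t_0\le1/\nu$. On the torus, let $\om$ be even. If $\|f(t_0)\|\le\eta_0$, then
\[
\sup_J\|f\|^2+\nu\int_J\|\na f\|^2dt\ls\|f(t_0)\|^2 .
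\]
\end{proposition}

\begin{proof}
We construct a functional $\mathcal F$ such that, as long as $\|f\|$ is small,
\begin{equation}\label{Fprop}
\mathcal F\sim\|f\|^2,\qquad\frac{d\mathcal F}{dt}+C^{-1}\nu\|\na f\|^2\le C\nu\|f\|^2 .
\end{equation}
The proposition then follows from Gronwall's inequality and a continuity argument.

{\bf Step 1.} Relative Casimirs.

For $p$ and $g$ as in Lemma \ref{L:g}, define
\[
\mathcal R_p=\iint\int_0^f\big(g(t,b+s)-g(t,b)\big)ds\,dxdy .
\]
Then $|\mathcal R_p|\ls\|f\|^2$, and $\mathcal R_p\sim\|f\|^2$ if $p=y$ or $p=\phi$. We omit the argument $t$. The time derivative of the inner integral is
\[
\big(g(\om)-g(b)\big)\pa_tf+\int_0^f\Big(g_t(b+s)-g_t(b)+\big(g_s(b+s)-g_s(b)\big)\pa_tb\Big)ds .
\]
By Lemma \ref{L:g}, the second term is $O(\nu f^2)$. In the first term we use $\pa_tf=\nu\Delta f-V\cdot\na\om$ and $\ip{g(\om)}{V\cdot\na\om}=0$. The function $g(\om)-g(b)$ vanishes at the walls, and its gradient is $g_s(\om)\na f+O(|f|)$. Hence
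\begin{equation}\label{Rp}
\frac{d\mathcal R_p}{dt}=\ip p{V\cdot\na\om}-\nu\iint g_s(\om)|\na f|^2+O\big(\nu\|f\|\|\na f\|\big).
\end{equation}
In the channel,
\[
\ip y{V\cdot\na\om}=\iint\pa_x\vp\,(b-\Delta\vp)=0.
\]
So $\mathcal F=\mathcal R_y$ satisfies \eqref{Fprop}. It remains to treat the torus.

{\bf Step 2.} The functional on the torus.

With $M,N$ to be fixed in Step 3, let
\[
\mathcal H=\mathcal R_\phi-\frac12\|\na\vp\|^2,\qquad\mathcal C_j=\mathcal R_{\cos jy}+\ip{\cos jy}f,\qquad\mathcal F=\mathcal H+M\sum_{j=1}^N\mathcal C_j^2 .
\]
We have $\frac12\frac d{dt}\|\na\vp\|^2=-\ip\vp{V\cdot\na\om}-\nu\|f\|^2$. Since $\phi+\vp=\psi$ and $\ip\psi{V\cdot\na\om}=0$, \eqref{Rp} gives
\[
\frac{d\mathcal H}{dt}+C^{-1}\nu\|\na f\|^2\le C\nu\|f\|^2 .
\]
The transport terms also cancel in the derivative of $\mathcal C_j$, so that $|\frac d{dt}\mathcal C_j|\ls\nu\|f\|+\nu\|\na f\|^2$. For $\|f\|\le1$ we have $|\mathcal C_j|\ls\|f\|$, and so
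\[
\Big|\frac d{dt}\mathcal C_j^2\Big|\ls\nu\|f\|^2+\nu\|f\|\|\na f\|^2 .
\]
For small $\|f\|$, this proves the differential inequality in \eqref{Fprop}. Clearly $\mathcal F\ls\|f\|^2$.

{\bf Step 3.} Coercivity.

We use convex duality, as in \cite{WG}. The inverse of $g$ has a Lipschitz derivative, which equals $K$ at $g(b)$. So Young's inequality gives, pointwise,
\[
\int_0^f\big(g(b+s)-g(b)\big)ds\ge f\vp-\int_0^\vp\big(g^{-1}(g(b)+s)-b\big)ds\ge f\vp-\frac12K\vp^2-C|\vp|^3 .
\]
Therefore
\[
\mathcal H\ge\frac12Q(\vp)-C\|f\|^3,\qquad Q(\vp)=\|\na\vp\|^2-\iint K\vp^2=Q(P_0\vp)+Q(\Pn\vp).
\]
By the inequality in \eqref{weq}, $Q(\Pn\vp)\gs\|\na\Pn\vp\|^2$. Since $f$ is even, $P_0\vp$ is a series in $\cos jy$, $j\ge1$. Fix $N=N(\sigma)$ with $N^2\ge2\sup K$. Then
\[
Q(P_0\vp)\ge\frac12\|\na P_0\vp\|^2-C\sum_{j=1}^N\ip{\cos jy}f^2 .
\]
Also $\mathcal C_j^2\ge\frac12\ip{\cos jy}f^2-C\|f\|^4$. So, for $M$ large and $\|f\|\le1$,
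\[
\mathcal F\ge C^{-1}\|\na\vp\|^2-C\|f\|^3 .
\]
On the other hand, $\mathcal F\ge\mathcal H\ge C^{-1}\|f\|^2-\frac12\|\na\vp\|^2$. A convex combination of these two bounds gives $\mathcal F\gs\|f\|^2$ when $\|f\|$ is small.
\end{proof}

\section{Nonlinear enhanced dissipation}

\subsection{The iteration}

\begin{proposition}\label{P:main}
Let $b^0$ solve $\pa_tb^0=\nu\pa_y^2b^0$ on $[0,T]$. Assume that $b^0(t)+h$ is admissible whenever $t\in[0,T]$ and $|h|_X\le\sigma$. On the torus, let $\om_0$ be even. There are $\ep_0,\nu_0,c_1,C>0$, depending only on $\delta$ and $\sigma$, with the following property. If $\nu\le\nu_0$ and $\|\om_0-b^0(0)\|\le\ep\le\ep_0$, then for each $t\in[0,T]$ there is $h(y)$ with $|h|_X\le C\ep^{1/10}$ and
\[
\|\Pn\om(t)\|\le\|\om(t)-b^0(t)-h\|\le C\ep\exp\Big(-c_1\sqrt\nu\,\big(t-C\ep^{\frac25}\nu^{-1}\big)_+\Big).
\]
\end{proposition}

\begin{proof}
Set
\[
\eta_n=2^{-n}\ep,\qquad\lambda_n=\nu^{\frac12}+\eta_n^{\frac25}.
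\]
We construct times $0=t_0<t_1<\cdots$ and solutions $b^n$ of the heat equation on $[t_n,T]$ such that
\begin{equation}\label{ind}
\|\om(t_n)-b^n(t_n)\|\le\eta_n,\qquad\sup_{[t_n,T]}|b^n-b^0|_X\le C_1\sum_{j<n}\eta_j^{\frac1{10}} .
\end{equation}
The constant $C_1$, and the constant $M$ below, depend only on $\delta$ and $\sigma$. We take $\ep_0$ and $\nu_0$ so small that $C_1\sum_{j\ge0}\eta_j^{1/10}\le\sigma$ and $2M\lambda_0\le1$, and so that $\ep_0$ is below the smallness constant of Proposition \ref{P:energy}.

Clearly \eqref{ind} holds for $n=0$. Suppose that it holds for some $n$. Then $b^n(t)$ is admissible. Let $f=\om-b^n$ and $J_n=[t_n,t_n+2M\lambda_n/\nu]$. On $J_n\cap[0,T]$, Proposition \ref{P:energy} gives
\begin{equation}\label{step}
\sup\|f\|^2+\nu\int\|\na f\|^2dt\le C\eta_n^2 .
\end{equation}
If $T\in J_n$, we set $t_{n+1}=T$ and stop.

Otherwise, note that $\|\pa_tU\|_{C^2}\ls\nu$ and $\lambda_n^2\ge\nu+\eta_n$. So Proposition \ref{P:mix} applies with $\eta=C\eta_n$ and $\kappa=C\lambda_n^2$. Together with \eqref{step}, it gives
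\[
\int_{J_n}\big(\|\Pn f\|^2+\lambda_n\|\na f\|^2\big)dt\le C_2\lambda_n\nu^{-1}\eta_n^2,
\]
where $C_2$ does not depend on $M$. Take $M=4C_2$. Then the second half of $J_n$ contains a time $t_{n+1}$ at which
\[
\|\Pn f\|^2+\lambda_n\|\na f\|^2\le\tfrac14\eta_n^2 .
\]
Let $h_n$ be the orthogonal projection of $P_0f(t_{n+1})$ on the span of the $e_j$ with $j\le\lambda_n^{-1/2}$. On the torus, $P_0f$ is even with zero mean. So in both cases $P_0f$ is a series in the $e_j$, and at time $t_{n+1}$,
\[
\|f-h_n\|^2\le\|\Pn f\|^2+\lambda_n\|\na f\|^2\le\eta_{n+1}^2 .
\]
By the Cauchy-Schwarz inequality and \eqref{step},
\[
|h_n|_X\le C_1\lambda_n^{-\frac94}\eta_n\le C_1\eta_n^{\frac1{10}} .
\]
Hence $b^{n+1}(t)=b^n(t)+e^{\nu(t-t_{n+1})\pa_y^2}h_n$ satisfies \eqref{ind}. In the channel, this is the Dirichlet heat flow.

Each completed step lasts at least $M\nu^{-1/2}$, so the construction reaches $T$. For $t\in[t_n,t_{n+1}]$, \eqref{step} gives $\|\om(t)-b^n(t)\|\le C2^{-n}\ep$, while
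\[
t\le2M\nu^{-1}\sum_{j\le n}\lambda_j\le C\ep^{\frac25}\nu^{-1}+2M(n+1)\nu^{-\frac12}.
\]
The proposition follows with $h=b^n(t)-b^0(t)$ and $c_1=(\log2)/(2M)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:general} and Corollary \ref{C:square}}
Let $b(s)=e^{s\pa_y^2}b_0$. Its derivative in $y$ solves the heat equation on $[0,\pi]$ with zero boundary values. By the maximum principle, $-\pa_yb(s)\ge c_0e^{-s}\sin y$ there, for some $c_0>0$. The set $\{b(s):0\le s\le\tau\}$ is compact for the norm $|\cdot|_X$. Near this set, the functions $B',\Phi',K$ of Lemma \ref{L:profile} depend continuously on $b$ in the uniform norm. Hence, by \eqref{spec}, the hypothesis of Proposition \ref{P:main} holds for $b^0(t)=b(\nu t)$, $T=\tau/\nu$, and some $\sigma>0$ independent of $\nu$. This proves Theorem \ref{T:general}.

For $b_0=\cos y-\beta\cos3y$, put $\beta_s=\beta e^{-8s}$ and $S=\sin3y/\sin y=1+2\cos2y$. Then $b_0'/\sin y=-1+3\beta S$, which is negative for small $\beta$, and
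\[
1+\frac{U_s''}{U_s}=1-\frac{1-3\beta_sS}{1-\beta_sS/3}=\frac83\beta_sS+O(\beta_s^2).
\]
The lowest eigenvalue $0$ of $-\pa_y^2$ is simple, with a constant eigenfunction, and $S$ has mean $1$. So for $\delta=1$, the lowest eigenvalue of the operator in \eqref{spec} is $\frac83\beta_s+O(\beta_s^2)$. It is positive if $\beta_0$ is small. \qed

\subsection{Proof of Theorem \ref{T:P}}
For $b=2y$, the function $f$ satisfies $\pa_tf+V\cdot\na f-2\pa_x\vp=\nu\Delta f$. Since $\ip{\pa_x\vp}f=0$, we get $\frac d{dt}\|f\|^2=-2\nu\|\na f\|^2$, and hence $\|f(t)\|\le\ep e^{-\nu t}$. This is enough when $\nu_0\le\nu\le1$.

For $\nu\le\nu_0$, Proposition \ref{P:main} applies with $b^0=2y$, a small $\sigma$, and any $T$. If $\ep\le\ep_0$, it gives the theorem. If $\ep>\ep_0$, we apply it from the time $\nu^{-1}\log(\ep/\ep_0)$, and use $\log(\ep/\ep_0)+\ep_0^{2/5}\le C\log(1+\ep^{2/5})$. \qed

\subsection{Proof of Theorem \ref{T:small}}
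Let $\delta<1$, and let $P_2$ be the orthogonal projection on $\operatorname{span}\{\cos y,\sin y\}$. As in \cite{LX,WZZ}, we use $E=\|V\|^2$ and $Y=\|\om\|^2-E$. By Fourier series, $Y\sim\|(I-P_2)\om\|^2$, and
\begin{equation}\label{EY}
E'=-2\nu(E+Y),\qquad Y'=-2\nu\big(\|\na\om\|^2-\|\om\|^2\big)\le-2\nu\Lambda Y .
\end{equation}
We also use the scaling
\begin{equation}\label{scale}
\om\mapsto A^{-1}\om(t_0+t/A),\qquad\nu\mapsto\nu/A,\qquad A>0,
\end{equation}
which maps solutions to solutions and preserves the elapsed diffusive time.

By \eqref{EY},
\begin{equation}\label{crude}
\|\Pn\om(t)\|\le C\ep e^{-\nu t}.
\end{equation}
This settles the case $\nu\ge\nu_0$, since the exponent in the theorem is then bounded. Let $\nu\le\nu_0$. For $b^0=e^{-\nu t}\cos y$ we have $K=1<\delta^{-2}$. So Proposition \ref{P:main} applies with $T=1/\nu$ and $\sigma=\sigma(\delta)$, and gives the theorem for $t\le1/\nu$.

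If $\ep_0$ is small, it also gives a profile $b(1/\nu)=e^{-1}\cos y+h$ with
\[
|h|_X\le C\ep^{\frac1{10}},\qquad\|\om(1/\nu)-b(1/\nu)\|\le C\ep e^{-c_1/(2\sqrt\nu)} .
\]
Continue $b$ by the heat flow, and let $f=\om-b$. Then $|e^{\nu t}b(t)-\cos y|_X\le C\ep^{1/10}$ for all $t\ge1/\nu$. So $e^jb(t)$ is admissible for $j\le\nu t\le j+1$, for each integer $j\ge1$. Proposition \ref{P:energy} and \eqref{scale} with $A=e^{-j}$ give
\[
\sup_{j\le\nu t\le j+1}\|f(t)\|\le C_3\|f(j/\nu)\|,
\]
provided that $e^j\|f(j/\nu)\|$ is below a fixed constant. Define $c_3>0$ by $(eC_3)^{c_3}=e^{c_1/4}$. For small $\ep_0$, induction on $j$ yields
\[
\|\Pn\om(t)\|\le\|f(t)\|\le C\ep e^{-c_1/(4\sqrt\nu)}\qquad\text{for }1\le\nu t\le c_3/\sqrt\nu .
\]
For $\nu t\ge c_3/\sqrt\nu$ we use \eqref{crude}. Decreasing $c_1$ and $\ep_0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{T:large} and of (\ref{avg})}
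We use the classical monotonicity of the Dirichlet quotient; see \cite{CFKM}. By \eqref{EY}, $q=Y/E$ satisfies
\[
q'\le-2\nu q(\Lambda-1-q),\qquad q(0)<\Lambda-1 .
\]
Hence
\[
q(t)\le q(0)e^{-2\nu(\Lambda-1-q(0))t},\qquad e^{-2\Lambda\nu t}E(0)\le E(t)\le E(0).
\]
Now $\|(I-P_2)\om\|^2\ls qE$ and $\|P_2\om\|^2=E(1+O(q))$. Since $\om$ is even, $P_2\om$ is a multiple of $\cos y$. So there is $\tau_1$, independent of $\nu$, such that
\[
\|\om(\tau_1/\nu)-A\cos y\|\le\ep_0|A|,
\]
where $|A|$ lies between two positive constants depending only on $\delta,E(0),Y(0)$. Translation by $\pi$ in $y$ preserves evenness, so we may assume $A>0$. Theorem \ref{T:small} and \eqref{scale} now give Theorem \ref{T:large} with $\tau_*=\tau_1+1$.

To prove \eqref{avg}, take $b=P_2\om$. By \eqref{EY},
\[
\sup\|f\|^2+\nu\int_0^\infty\|\na f\|^2dt\ls\ep^2,\qquad\|b(t)\|^2=e^{-2\nu t}\|\cos y\|^2+O(\ep).
\]
So for $t\le1/\nu$, $b(t)$ is a translate of an admissible profile. Moreover, $\pa_tb=-\nu b-P_2\na\cdot(vf)$ is $O(\nu+\ep^2)$ in any norm. Proposition \ref{P:mix} with $\kappa=C(\nu+\ep)$ gives \eqref{avg}. \qed

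\section{Lower bound on the waiting time}

In this section we prove Theorem \ref{T:lower}. The obstruction is that a concentrated vortex has more energy than any shear flow into which it can be mixed. Dolce and Drivas \cite{DD} used this idea for the Euler equations.

Let $E(h)=\ip h{(-\Delta)^{-1}h}$, where $(-\Delta)^{-1}$ annihilates constants. Fix a smooth even $\zeta\ge0$, supported in the unit disc, with integral $1$. For small $0<\ell\le r$, let
\[
\vartheta_0=\frac\ell r\zeta\Big(\frac xr,\frac y\ell\Big),\qquad\Gamma=\iint\vartheta_0=\ell^2,\qquad\om_0=\cos y+\vartheta_0-\frac\Gamma{|\T^2_\delta|}.
\]
The constants $C$ below do not depend on $r,\ell,\nu$. We have
\[
Y(0)\le\|\om_0-\cos y\|^2\le C\ell^3/r\le C\Gamma.
\]
The Green function of the torus is at least $\frac1{2\pi}\log\frac1{|z|}-C$, and $\cos y\ge1-\Gamma/2$ on the support of $\vartheta_0$. So, with $E_0=\|\cos y\|^2$,
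\[
E(\om_0)\ge E_0+2\Gamma+\Gamma^2\Big(\frac1{2\pi}\log\frac1r-C\Big).
\]
Let $s=\nu t\le\Gamma$. By \eqref{EY},
\begin{equation}\label{low}
E(\om(t))\ge e^{-2s}E(\om_0)-2sY(0)\ge e^{-2s}E_0+2\Gamma+\Gamma^2\Big(\frac1{4\pi}\log\frac1r-C\Big).
\end{equation}

To bound the energy of the shear part, write $\om=\om_1+\vartheta-\Gamma/|\T^2_\delta|$. Here $\om_1$ and $\vartheta$ solve the linear equation $\pa_tu+V\cdot\na u=\nu\Delta u$ with data $\cos y$ and $\vartheta_0$. Then $\om_1$ has zero mean and $\|\om_1\|^2\le e^{-2s}E_0$, while $\vartheta\ge0$ has integral $\Gamma$. Let $h=P_0\om_1-P_2\om_1$. Then
\[
E(P_0\om_1)\le\|P_2\om_1\|^2+\tfrac14\|h\|^2\le e^{-2s}E_0-\tfrac34\|h\|^2,\qquad(-\Delta)^{-1}P_0\om_1\le1+C\|h\|.
\]
The Green function of the circle is bounded, so $E(P_0\vartheta)\le C\Gamma^2$. Therefore
\[
E(P_0\om(t))\le e^{-2s}E_0-\tfrac34\|h\|^2+2\Gamma(1+C\|h\|)+C\Gamma^2\le e^{-2s}E_0+2\Gamma+C\Gamma^2 .
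\]
Subtract this from \eqref{low}, and fix $r$ small enough. We obtain
\[
\|\Pn V(t)\|^2=E(\om(t))-E(P_0\om(t))\ge\Gamma^2\qquad\text{for }\nu t\le\Gamma .
\]
Finally, take $\ell$ to be a small fixed multiple of $\ep^{2/3}$. Then $\|\om_0-\cos y\|\le\ep$ and $\Gamma=c_2\ep^{4/3}$. \qed

\end{document}
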